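\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\rhobar}{\bar{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sel}{Sel}
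\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pr}{pr}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{slogan}{Slogan}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title[Derived Hecke operators and motivic classes]{On the rationality of derived Hecke operators and the motivic conjecture of Venkatesh over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_n$ over a CM field $F$, cohomological of regular weight. We show that the $p$-adic derived Hecke operators on the $\Pi$-part of cohomology, for all $p$, and the archimedean operators of Prasanna--Venkatesh lie in a single space of operators defined over a number field. For polarisable $\Pi$, under mild assumptions on $F$ and on the Galois representation $\rho$, we identify the dual of this space with a space of motivic classes whose \'etale regulators form a rational structure on $H^1_f(F,\ad\rho(1))$. This proves Venkatesh's motivic rationality conjecture for these representations, in every cohomological degree.
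\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Langlands programme attaches a motive to each algebraic cuspidal automorphic representation, and asks how the invariants of one are reflected in the other. Venkatesh has proposed that this dictionary should also cover \emph{extensions} of motives, and that these are visible in the topology of locally symmetric spaces \cite{PV,Ven}. We summarise his proposal as follows.
\begin{slogan}
A system of Hecke eigenvalues is spread over several degrees of the rational cohomology of an arithmetic group by an action of the motivic cohomology of its adjoint motive.
\end{slogan}
The slogan makes two claims. One is that a realisation of motivic cohomology acts on cohomology with $p$-adic or complex coefficients. The other, which is the subject of this article, is that the action is defined over a number field and that its rational structure is the motivic one.

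Let $F$ be a CM field of degree $2d$, let $n\geq 2$, and let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$ which is cohomological for an algebraic representation $V$. Let $Y$ be the tower of locally symmetric spaces of $\GL_n/F$. For a large enough number field $E$, the multiplicity space
\[
 H^\ast=\Hom_{\GL_n(\A_F^\infty)}\big(\Pi_f,H^\ast(Y,V)\big)
\]
is a graded $E$-vector space with $\dim H^{q_0+i}=\binom{l_0}{i}$, where $q_0=dn(n-1)/2$ and $l_0=dn-1$. Fix an embedding of $E$ into a $p$-adic field $L$, let $\rho\colon\Gamma_F\to\GL_n(L)$ be the Galois representation of $\Pi$ \cite{HLTT,Sch}, and put
\[
 \Sel=H^1_f(F,\ad\rho(1)).
\]
In \cite{Ven}, Venkatesh defines \emph{derived Hecke operators} of degree $1$ on $H_L^\ast$. They are limits of Hecke correspondences at primes $\q$ of norm congruent to $1$ modulo $p^N$, twisted by a discrete logarithm of $\F_\q^\times$. Under Taylor--Wiles hypotheses he proves a reciprocity law which indexes these operators by $\Sel^\vee$, and so obtains an action of $\bigwedge\Sel^\vee$. The central conjecture of his paper is the following.
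\begin{conjecture}[{\cite[\S1.3]{Ven}}]
Let $\mathsf M\subset\Sel$ be the $E$-space of classes coming from the motivic cohomology of the adjoint motive. Granting that $\mathsf M\otimes_EL=\Sel$, the subalgebra $\bigwedge\mathsf M^\vee\subset\bigwedge\Sel^\vee$ preserves $H^\ast\subset H_L^\ast$.
\end{conjecture}
Much is known about the first claim of the slogan. Actions of Selmer groups were constructed by Hansen--Thorne \cite{HT} and Galatius--Venkatesh \cite{GV}, and most recently by Molin \cite{Mol}, who obtains a free action of the characteristic $0$ derived deformation ring under weak local assumptions. These constructions are $p$-adic and carry no information about the subspace $H^\ast\subset H^\ast_L$. Much less is known about the second claim. The conjecture holds for tori \cite{Ven}. Its archimedean form is supported by period computations \cite{PV,HP}. Its analogue for weight one forms has been tested numerically \cite{HV} and proved for dihedral forms under ramification hypotheses \cite{DHRV}. We know of no case in the literature of the conjecture above for a cuspidal representation of a non-abelian group.

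We say that $\Pi$ has \emph{regular weight} if the highest weight of $V$ is strictly dominant at every embedding of $F$. Our first result needs no other assumption.
\begin{theorem}[Theorem \ref{thm_rat}]\label{thm_introA}
Suppose that $\Pi$ has regular weight. There is an $E$-space $\fv$ of degree $1$ endomorphisms of $H^\ast$ such that $H^\ast$ is free of rank $1$ over $\bigwedge\fv$. The space $\fv\otimes_E\C$ is the space of archimedean operators and, for every $p$, the derived Hecke operators lie in $\fv\otimes_EL$.
\end{theorem}
Our main result says that $\fv^\vee$ consists of motivic classes. We call $\Pi$ \emph{polarisable} if some twist of it by an algebraic Hecke character is conjugate self-dual.
\begin{theorem}[Theorem \ref{thm_main}]\label{thm_introB}
Suppose that $F$ properly contains an imaginary quadratic field, and that $\Pi$ is polarisable of regular weight. Over a finite extension $F'/F$, there exist a motive $W$ of rank $n^2$ with a bilinear form, and an $E$-linear map $\gamma\mapsto Z_\gamma$ from $\fv^\vee$ to motivic cohomology. For every $p$ satisfying the assumptions of Theorem \ref{thm_main}, they have the following properties.
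\begin{enumerate}
\item[(i)] The derived Hecke operators span $\fv_L$, and Venkatesh's reciprocity law defines an isomorphism $\kappa\colon\fv_L^\vee\cong\Sel$.
\item[(ii)] There is a Galois-equivariant isometry $W_L\cong\ad\rho|_{\Gamma_{F'}}$ under which the \'etale regulator of $Z_\gamma$ equals $\kappa(\gamma)|_{\Gamma_{F'}}$.
\end{enumerate}
\end{theorem}
Thus $\Sel$ has a basis of motivic classes whose dual basis preserves rational cohomology, and the conjecture follows (Corollary \ref{cor_conj}). For example, the theorem applies to the base change to $F$ of any non-CM Hilbert modular form over $F^+$ with weights at least $3$ of the same parity, at all large primes which split in the imaginary quadratic subfield.

We should say what is not proved. We do not show that the regulator is injective on all of motivic cohomology; this is a standing assumption in \cite{Ven}, and Theorem \ref{thm_introB} does not need it. We show that the classes $Z_\gamma$ satisfy the Bloch--Kato conditions, but not that they extend to an integral model. Finally, $W$ is cut out by algebraic operators in the cohomology of a smooth variety, and we do not lift it to a Chow motive.

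Let us describe the proofs. Because the weight is regular, the Speh representation of $\GL_{2n}$ built from two copies of $\Pi$ is cohomological. Restricting its classes to the boundary gives a rational subspace of $H^\ast\otimes H^\ast$, which turns out to be the image of the comultiplication of an exterior algebra. The derived Hecke operators of $\GL_{2n}$ preserve this subspace. Those of $\GL_n$ are therefore coderivations, and the coderivations of degree $1$ form the space $\fv$.

When $\Pi$ is polarisable, the Speh representation descends to $U(n,n)$. It contributes a Tate class $\phi$ of degree $2q_0$ to the cohomology of the Shimura variety, and a copy $W$ of the adjoint motive in degree $2q_0+2$. The cusps contribute $H^{q_0+1}$ in the degree between these, and this produces the classes $Z_\gamma$. For $n=1$ the construction gives the Kummer--Chern--Eisenstein extensions of Harder and Caspar \cite{Cas}; see also \cite{DS,Sil}. To compute the regulator at a prime $q$, we pair $Z_\gamma$ with Tate classes which exist only modulo $q$. These are obtained from $\phi$ by a component of the Hecke correspondence, weighted by the Chern class of the Lie algebra of the kernel of the isogeny. Near a cusp this Chern class is a discrete logarithm, so the pairing is a derived Hecke operator. We also compute the intersection numbers of the Tate classes as $q\to1$, which removes what would otherwise be an unknown $p$-adic scalar.

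It remains to prove the reciprocity law. This concerns first-order deformations, so local-global compatibility modulo a nilpotent ideal does not suffice. We use instead the observation that a class in the image of a derived Hecke operator lifts to torsion-free coefficients. After a twist, it then comes from the middle cohomology of the Shimura variety. Together with the upper bound provided by Theorem \ref{thm_introA}, this gives the reciprocity law without patching.

\subsection*{Outline}
Section \ref{sec_prelim} introduces the archimedean and derived Hecke operators. Theorem \ref{thm_introA} is proved in Section \ref{sec_rat}. In Section \ref{sec_mot} we construct the motivic classes and compute their reductions; no assumption on $p$ is made there. Section \ref{sec_main} contains the reciprocity law and the proof of the main theorem.

\subsection*{Notation and conventions}
We regard $F\subset\overline F$ and $E$ as subfields of $\C$. We write $c$ for complex conjugation and $\widetilde F$ for the normal closure of $F$. Galois groups are denoted by $\Gamma$, and $\Frob$ is the arithmetic Frobenius. The fields $E\supset\widetilde F$ and $L$ are enlarged when necessary, the former independently of $p$. In particular, $L$ contains the eigenvalues of all elements of $\rho(\Gamma_F)$. We write $\O$ for its ring of integers and put $\O_m=\O/p^m$. We fix a generator $(\zeta_{p^m})_m$ of $\Z_p(1)$.

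We also fix a non-principal ultrafilter on $\mathbb N$. Limits over $N$ are taken along it, and `for most $N$' means for all $N$ in one of its members. The $k$th elementary symmetric polynomial is $S_k$, and $\partial_i=x_i\,\partial/\partial x_i$. The symbol $\pm$ in Sections \ref{ssec_red} and \ref{ssec_def} denotes a sign which depends only on conventions. Normalised parabolic induction is denoted by $\times$.

\section{Preliminaries}\label{sec_prelim}
In this section, we define the operators to be compared and record some standard facts.

\subsection{Locally symmetric spaces}\label{ssec_lss}
For a linear algebraic group $\mathbf G/\Q$ and a neat level $K$, put $Y_{\mathbf G}=\mathbf G(\Q)\backslash\mathbf G(\A)/K_\infty K$. We do not divide by the split centre, which would not change the homotopy type. We suppress $K$, and pass to the colimit over $K$ when we speak of the action of $\mathbf G(\A^\infty)$. An algebraic representation $V$ defines a local system, and a $K_p$-stable lattice $V_\O\subset V_L$ defines an integral structure on it. For reductive $\mathbf G$, the cohomology of $Y_{\mathbf G}$ is computed by automorphic forms and decomposes according to cuspidal support \cite{Fra,FS}.

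We write $Y$ for the space of $\GL_n/F$. The generalised eigenspace of $\Pi$ in $H^\ast(Y,V)$ is $\Pi_f\otimes H^\ast$. By \cite{Clo}, there is an integer $w$ such that at every archimedean place $v$ we have
\[
 \Pi_v=\chi_{v,1}\times\dots\times\chi_{v,n},\qquad\chi_{v,i}(z)=z^{a_{v,i}}\bar z^{\,w-a_{v,i}},\qquad a_{v,i}\in\tfrac{n-1}2+\Z .
\]
The weight is regular if and only if we can arrange that $a_{v,i}-a_{v,i+1}\geq2$ for all $v$ and $i$.

Let $\fa^\ast=\C^{dn}$. Deforming $\chi_{v,i}$ to $\chi_{v,i}|\cdot|^{s_{v,i}}$ gives a map $\fa^\ast\to\Ext^1(\Pi_\infty,\Pi_\infty)$. By \cite[III.3.3]{BW}, the Yoneda product makes $H^\ast(\mathfrak g,K_\infty;\Pi_\infty\otimes V)$ a free $\bigwedge\fa^\ast$-module on one generator of degree $q_0$. The space $H^\ast_\C$ is the quotient of this module by $\nu=(1,\dots,1)$. We call the elements of $\fa^\ast/\nu$ the \emph{archimedean operators}; they are the operators which Prasanna--Venkatesh index by Deligne cohomology. Those with $s_{v,i}$ independent of $i$ are the cup products with the classes in $\Hom(\O_F^\times,\C)$, pulled back by the determinant.

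\subsection{Derived Hecke operators}\label{ssec_dho}
Let $\fQ$ be a prime of $\overline F$ above a place $\q$ of $F$. Suppose that $\q$ is prime to the level and has norm $q\equiv1\bmod p^m$. Define $\log\colon\F_\q^\times\to\Z/p^m$ by
\[
 x^{(q-1)/p^m}\equiv\zeta_{p^m}^{\log x}\pmod\fQ .
\]
A point of $Y$ determines a lattice $\Lambda$ over $\O_{F_\q}$. Let $Y_{\q,k}$ classify in addition a lattice $\Lambda\subset\Lambda'\subset\q^{-1}\Lambda$ with $\dim\Lambda'/\Lambda=k$, and let $p_1,p_2\colon Y_{\q,k}\to Y$ be the maps given by $\Lambda$ and $\Lambda'$. The rank one $\F_\q$-local system $\det(\Lambda'/\Lambda)$ has a class in $H^1(Y_{\q,k},\F_\q^\times)$, whose logarithm we denote by $\mathsf s$. On $H^\ast(Y,V_\O/p^m)$, put
\[
 T_{\q,k}(x)=p_{1\ast}p_2^\ast x,\qquad\Theta_{\fQ,k}(x)=p_{1\ast}(\mathsf s\cup p_2^\ast x).
\]
The operator $T_{\q,k}$ acts on $\Pi$ by $q^{-k(k-1)/2}S_k(\beta)$. We call $\beta=(\beta_1,\dots,\beta_n)$ the \emph{parameter} of $\Pi$ at $\q$. It consists of the eigenvalues of $q^{n-1}\rho(\Frob_\fQ)$.

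\begin{definition}
A \emph{Taylor--Wiles sequence} is a sequence $\bq=(\fQ_N)_{N\geq1}$ of primes of $\overline F$, such that the norm $q_N$ of $\q_N=\fQ_N\cap F$ is a prime congruent to $1$ modulo $p^N$. Its \emph{Frobenius} is $g=\lim\Frob_{\fQ_N}\in\Gamma_{F(\zeta_{p^\infty})}$. We call $g$ and $\bq$ \emph{regular} if $\rho(g)$ has distinct eigenvalues, and \emph{residually regular} if $\rhobar(g)$ does.
\end{definition}
By the Chebotarev density theorem, every $g\in\Gamma_{F(\zeta_{p^\infty})}$ is the Frobenius of such a sequence. If $g$ fixes a finite Galois extension of $\Q$, then $q_N$ splits completely in it for most $N$.

At a fixed level, the groups $H^\ast(Y,V_\O/p^m)$ are finite. We may therefore take the limit over $N$ and then over $m$, and obtain the \emph{derived Hecke operators}
\[
 \Theta_{\bq,k}=\lim\Theta_{\fQ_N,k}\in\End\big(H^\ast(Y,V_L)\big).
\]
They are compatible with change of level and commute with $\GL_n(\A_F^\infty)$, so they act on $H^\ast_L$. Suppose that $\bq$ is regular, and let $\alpha=\lim\beta$ be the tuple of eigenvalues of $\rho(g)$. The matrix $(\partial_iS_k(\alpha))$ is invertible, and we define $\theta_{\bq,i}\in\End(H^\ast_L)$ by
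\begin{equation}\label{eq_theta}
 \Theta_{\bq,k}=\sum_{i=1}^n\partial_iS_k(\alpha)\,\theta_{\bq,i},\qquad k=1,\dots,n.
\end{equation}

Let $\psi$ be an algebraic Hecke character. Cup product with a class of degree $0$ identifies the spaces $H^\ast$ of $\Pi$ and $\Pi\otimes\psi$. This identification commutes with the archimedean operators, and multiplies $T_{\q,k}$ and $\Theta_{\fQ,k}$ by $\psi(\q)^{-k}$. In particular, it preserves the operators $\theta_{\bq,i}$. We will therefore twist $\Pi$ freely.

\subsection{Parabolic subgroups}
Let $P=M\ltimes U$ with $M$ reductive and $U$ a vector group, and choose the level compatibly. Then $\pr\colon Y_P\to Y_M$ is a torus bundle. Let $\tV$ be an algebraic representation of $P$. An irreducible $M$-submodule $V'\subset H^j(U,\tV)$ defines a class
\[
 \mathsf k\in\Hom_M\big(V',H^j(U,\tV)\big)=H^j\big(P,\Hom(V',\tV)\big)
\]
in algebraic group cohomology, and hence a map $\mathsf k_\ast\colon H^i(Y_M,V')\to H^{i+j}(Y_P,\tV)$ given by $x\mapsto\pr^\ast x\cup\mathsf k$.
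\begin{lemma}\label{lem_kostant}
\begin{enumerate}
\item[(1)] The sum of the maps $\mathsf k_\ast$, over a decomposition of $H^\ast(U,\tV)$, is an isomorphism onto $H^\ast(Y_P,\tV)$.
\item[(2)] A non-zero multiple of $\mathsf k$ is defined over $\O$. Its two pullbacks to any Hecke correspondence away from $p$ agree.
\item[(3)] For any $\O$-local system $\mathcal M$ on $Y_M$, the kernel of the resulting map
\[H^i(Y_M,V'_\O\otimes\mathcal M)\to H^{i+j}(Y_P,\tV_\O\otimes\mathcal M)\]
is killed by a power of $p$ which is independent of $\mathcal M$ and of the level away from $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the theorems of van Est and Leray--Hirsch. A polynomial cocycle representing $\mathsf k$ is continuous, hence bounded, on the compact group $K_p\subset P(\Q_p)$. So a multiple of $\mathsf k$ is pulled back from an integral class of $K_p$, which gives (2). Poincar\'e duality for $U$ gives a class $\mathsf k'$ of the same kind, in degree $\dim U-j$, such that the fibre integral of $\mathsf k\cup\mathsf k'$ is a non-zero scalar on $V'$. Part (3) follows from the projection formula.
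\end{proof}

\subsection{Bloch--Kato Selmer groups}\label{ssec_sel}
Suppose that $\Pi$ is polarisable and that the Zariski closure of $\rho(\Gamma_F)$ contains $\SL_n$. The representation $\rho$ is pure at every place $v\nmid p$ \cite{Car}, so $H^1_f(F_v,\ad\rho(1))=0$ at these places. The Greenberg--Wiles formula gives
\begin{equation}\label{eq_GW}
 \dim\Sel=l_0+\dim H^1_f(F,\ad\rho)\geq l_0;
\end{equation}
compare \cite[Prop.~2.3.1]{Mol}. The decomposition $\ad\rho=L\oplus\ad^0\rho$ exhibits $\O_F^\times\otimes L$ as a direct summand of $\Sel$.

Let $g\in\Gamma_{F(\zeta_{p^\infty})}$ be regular, and let $e_1,\dots,e_n\in\ad\rho$ be the eigenprojectors of $\rho(g)$. For a cocycle $y$ with values in $\ad\rho(1)$, the number
\[
 \loc_{g,i}(y)=\tr\big(y(g)e_i\big)
\]
depends only on the class of $y$.
\begin{lemma}\label{lem_sel}
Let $F'/F$ be finite, and let $\Gamma_1\subset\Gamma_{F'(\zeta_{p^\infty})}$ be the kernel of $\ad\rho$. Then restriction $H^1(F',\ad\rho(1))\to\Hom(\Gamma_1,\ad\rho)$ is injective. If $g$ is regular, the functionals $\loc_{hg,i}$ with $h\in\Gamma_1$ span $\Sel^\vee$.
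\end{lemma}
\begin{proof}
The image of $\Gamma_{F'}$ in $\PGL_n(L)$ is Zariski dense, so its Lie algebra is semisimple. Hence some element of $\Gamma_{F'}$ acts trivially on $\ad\rho$ and non-trivially on $L(1)$. It is central in $\Gamma_{F'}/\Gamma_1$, and so $H^1(\Gamma_{F'}/\Gamma_1,\ad\rho(1))=0$. This proves injectivity. If $y\in\Sel$ is non-zero, then $y(\Gamma_1)$ spans a non-zero subrepresentation of $\ad\rho$. This subrepresentation contains $L$ or $\ad^0\rho$, so it is not orthogonal to all the $e_i$. We conclude because $\loc_{hg,i}(y)-\loc_{g,i}(y)=\tr(y(h)e_i)$.
\end{proof}

\section{Rationality of derived Hecke operators}\label{sec_rat}
The purpose of this section is to prove the following result, which makes no use of Galois representations.
\begin{theorem}\label{thm_rat}
Suppose that $\Pi$ has regular weight. There is an $E$-subspace $\fv\subset\End(H^\ast)$ such that $\fv\otimes_E\C=\fa^\ast/\nu$. In particular, $\dim\fv=l_0$ and $H^\ast=\bigwedge\fv\otimes H^{q_0}$. For every $p$, every $E\hookrightarrow L$ and every Taylor--Wiles sequence $\bq$, the operators $\Theta_{\bq,k}$ lie in $\fv_L$.
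\end{theorem}

\subsection{Residual cohomology of \texorpdfstring{$\GL_{2n}$}{GL(2n)}}
Let $\widetilde Y$ be the locally symmetric space of $\GL_{2n}/F$, and let $P=M\ltimes U$ be the parabolic subgroup of type $(n,n)$. Put $\Pi'=\Pi|\det|^{(1-n)/2}$ and
\[
 I_\pm=\Pi'|\det|^{\pm1/2}\times\Pi'|\det|^{\mp1/2}.
\]
Then $I_-$ is the unnormalised induction of $\Pi_M=\Pi\otimes\Pi|\det|^{1-n}$. The residues of the Eisenstein series attached to $I_+$ form the Speh representation $\Sigma$. The constant term identifies $\Sigma$ with the unique irreducible subrepresentation of $I_-$.

The numbers $a_{v,i}\pm\frac12$ are distinct, because the weight is regular. Hence $I_{\pm,\infty}$ has the infinitesimal character of $\tV^\vee$ for an algebraic representation $\tV$ of $\GL_{2n}/F$. By Kostant's theorem, the coefficient system of $\Pi_M$ occurs exactly once in $H^\ast(U,\tV)$, say in degree $j$. Restriction to $Y_P$, Lemma \ref{lem_kostant}(1) and projection to the $\Pi_M$-part give a map
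\begin{equation}\label{eq_res}
 H^{\ast+j}(\widetilde Y,\tV)\to\Pi_{M,f}\otimes H^\ast\otimes H^\ast .
\end{equation}
Its image is stable under $M(\A^\infty)$. It is therefore equal to $\Pi_{M,f}\otimes\mathcal I$ for an $E$-subspace $\mathcal I\subset H^\ast\otimes H^\ast$. For an endomorphism $\theta$ of $H^\ast$ of degree $1$, put $\Delta(\theta)=\theta\otimes1+1\otimes\theta$, with the Koszul sign rule.

\begin{proposition}\label{prop_image}
The space $\mathcal I_\C$ is generated from $H^{q_0}\otimes H^{q_0}$ by the operators $\Delta(s)$ with $s\in\fa^\ast$.
\end{proposition}
\begin{proof}
We write $H^\ast(\pi)$ for the relative Lie algebra cohomology of $\pi\otimes\tV$.

\textbf{Step 1: the archimedean computation.} Fix $v\mid\infty$ and put $\chi_i^\pm=\chi_{v,i}|\cdot|^{(1-n)/2\pm1/2}$. For $i\neq i'$, the ratio $\chi_i^+/\chi_{i'}^-$ is $z^{1+m}\bar z^{1-m}$ with $|m|\geq2$. The two exponents have opposite signs, so $\chi_i^+\times\chi_{i'}^-$ is irreducible. Normalised intertwining operators therefore give isomorphisms
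\[
 I_{\pm,v}\cong(\chi_1^\pm\times\chi_1^\mp)\times\dots\times(\chi_n^\pm\times\chi_n^\mp).
\]
These extend holomorphically to small deformations of the $2n$ characters, and so respect the Yoneda actions. Under the isomorphism for $I_{-,v}$, the representation $\Sigma_v$ is induced from the one-dimensional subrepresentations of the factors $\chi_i^-\times\chi_i^+$.

The description of the cohomology of an induced module in \cite[III.3.3]{BW} is functorial in the inducing module. We apply it to the parabolic subgroup of type $(2,\dots,2)$. Up to a shift of degree, it identifies $H^\ast(\Sigma_v)\to H^\ast(I_{-,v})$ with the $n$th tensor power of
\[
 H^\ast\big(\mathfrak{gl}_2(\C),U(2);\C\big)\to H^\ast\big(\mathfrak{gl}_2(\C),U(2);|\cdot|^{-1/2}\times|\cdot|^{1/2}\big).
\]
The source is an exterior algebra on classes $x_1,x_3$ of degrees $1$ and $3$. The target is the exterior algebra on the two deformation directions $s^-,s^+$. The map sends $1$ to $1$ and $x_1=d\log|\det|$ to $s^-+s^+$. It kills the classes of degree at least $3$, since the target vanishes there.

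Now take the product over $v$. The module $H^\ast(I_{-,\infty})$ is free over $\bigwedge(\fa^\ast\oplus\fa^\ast)$ on a generator of degree $b=j+2q_0$. The image of $H^\ast(\Sigma_\infty)$ is generated from this element by the diagonal copy of $\fa^\ast$. The cohomology of $|\cdot|^{1/2}\times|\cdot|^{-1/2}$ begins in degree $2$, so $H^i(I_{+,\infty})=0$ for $i<b+2dn$.

\textbf{Step 2: the global computation.} By the theorem of Jacquet--Shalika, only automorphic forms with the cuspidal support of $I_+$ contribute to \eqref{eq_res}. The space of these forms contains $\Sigma$, and the quotient is an increasing union of successive extensions of copies of $I_+$ \cite[Thm.~14]{Fra}. By Step 1, its cohomology in degrees below $b+2dn$ comes from $\Sigma$. The target of \eqref{eq_res} only involves degrees up to $b+2l_0<b+2dn$. Finally, restriction to $Y_P$ is computed by the constant term. Hence $\mathcal I_\C$ is the image of
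\[
 H^\ast(\Sigma_\infty)\to H^\ast(I_{-,\infty})\to H_\C^\ast\otimes H^\ast_\C ,
\]
where the second map is the quotient by $(\nu,0)$ and $(0,\nu)$. We conclude by Step 1.
\end{proof}

\subsection{Coderivations}
We define
\[
 \fv=\{\theta\in\End(H^\ast)\text{ of degree }1\mid\Delta(\theta)\mathcal I\subset\mathcal I\}.
\]
This is a linear condition, so the formation of $\fv$ commutes with extension of scalars.
\begin{lemma}\label{lem_coder}
We have $\fv_\C=\fa^\ast/\nu$.
\end{lemma}
\begin{proof}
Proposition \ref{prop_image} shows that $\fa^\ast/\nu\subset\fv_\C$. It also shows that, if we identify $H^\ast_\C$ with $\bigwedge(\fa^\ast/\nu)$, then $\mathcal I_\C$ is the image of the comultiplication $\mu$.

Let $\theta\in\fv_\C$. After subtracting an archimedean operator, we may assume that $\theta(1)=0$. Suppose that $\theta$ vanishes on $\bigwedge^i$ for all $i<k$, where $k\geq1$, and let $x\in\bigwedge^k$. Then
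\[
 \Delta(\theta)\mu(x)=\theta x\otimes1+1\otimes\theta x .
\]
This element lies in $\mathcal I_\C$, so it equals $\mu(\theta x)$. The component $\bigwedge^{k+1}\to\bigwedge^k\otimes\bigwedge^1$ of $\mu$ is injective, and therefore $\theta x=0$. By induction, $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rat}]
It remains to show that $\Theta_{\bq,k}\in\fv_L$. Over $Y_P$, the lattice $\Lambda$ is an extension of a lattice $\Lambda_2$ by a lattice $\Lambda_1$, both of rank $n$. A subspace $J\subset\q^{-1}\Lambda/\Lambda$ of dimension $k$ determines subspaces $J_i\subset\q^{-1}\Lambda_i/\Lambda_i$ of dimensions $k_i$, where $k_1+k_2=k$. Each pair $(J_1,J_2)$ arises from $q^{k_2(n-k_1)}$ subspaces $J$, and $\det J=\det J_1\otimes\det J_2$. By Lemma \ref{lem_kostant}(2), the operator $\Theta_{\fQ,k}$ of $\GL_{2n}$ therefore corresponds under $\mathsf k_\ast$ to
\[
 \sum_{k_1+k_2=k}q^{k_2(n-k_1)}\big(\Theta_{\fQ,k_1}\otimes T_{\q,k_2}+T_{\q,k_1}\otimes\Theta_{\fQ,k_2}\big).
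\]
In the limit we have $q\to1$, and the twist by $|\det|^{1-n}$ has no effect. Put $\Theta(x)=\sum_k\Theta_{\bq,k}x^k$. We find that \eqref{eq_res} intertwines the corresponding series for $\GL_{2n}$ with
\[
 \prod_{i=1}^n(1+\alpha_ix)\cdot\Delta(\Theta(x)).
\]
The coefficients of this series therefore preserve $\mathcal I_L$. The first factor is invertible in $L[[x]]$, so each $\Delta(\Theta_{\bq,k})$ preserves $\mathcal I_L$.
\end{proof}

\section{Motivic classes on unitary Shimura varieties}\label{sec_mot}
In this section, we construct the motive $W$ and the classes $Z_\gamma$, and express derived Hecke operators through their regulators. The prime $p$ is arbitrary.

\textbf{From now on}, $F$ contains an imaginary quadratic field $F_0$, we have $d\geq2$, and $\Pi$ is polarisable of regular weight. Throughout this section, we twist $\Pi$ so that $\Pi=\Pi_0|\det|^{(n-1)/2}$, where $\Pi_0^c\cong\Pi_0^\vee$. Then each archimedean component of $\Pi_0$ is induced from characters $(z/\bar z)^{a_i}$ with $a_i\in\Z$ and $a_i-a_{i+1}\geq2$. The representation $\Pi_0$ is tempered at every place \cite{Car}.

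\subsection{Residual cohomology of \texorpdfstring{$U(n,n)$}{U(n,n)}}\label{ssec_unitary}
Let $\mathbf U$ be the quasi-split unitary group in $2n$ variables for $F/F^+$, and let $P$ now be its Siegel parabolic subgroup. We identify the Levi factor of $P$ with $\GL_n/F$ through its action on the Lagrangian subspace fixed by $P$. At a principal level, $X=Y_{\mathbf U}$ is open and closed in a PEL Shimura variety \cite[\S2.1]{CS}, of dimension
\[
 D=dn^2=2q_0+dn .
\]
Let $\mathcal A\to X$ be the universal abelian scheme. Each $v\mid\infty$ corresponds to an embedding $\tau$ of $F$ which is the identity on $F_0$. We let $\ell_v$ be the first Chern class of the summand $\omega_\tau$ of the Hodge bundle. Rationally, it is also the first Chern class of $\omega_{\bar\tau}$.

Let $X_\infty$ be the link of the zero-dimensional cusps in the minimal compactification $\jmath\colon X\to X^\ast$. Its cohomology is the sum of the stalks of $R\jmath_\ast$ at these cusps. Up to homotopy, $X_\infty$ is the Siegel stratum of the Borel--Serre boundary, and $Y_P$ is open and closed in it.

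Given the level, let $F'$ be the compositum of $\widetilde F$ with the ray class field of $F_0$ modulo a sufficiently divisible integer. It is Galois over $\Q$ and abelian over $\widetilde F$. The components of $X$, its zero-dimensional cusps, the toroidal strata above them and any finite set of Hecke correspondences are defined over a cyclotomic extension of $\widetilde F$. We take them to be defined over $F'$. In particular, we may assume that $\Gamma_{F'}$ commutes with the Hecke algebra of $\mathbf U$ on cohomology.

Let $I_\pm$ now denote the normalised induction to $\mathbf U$ of $\Pi_0|\det|^{\pm1/2}$. Thus $I_-$ is the unnormalised induction of $\Pi$. The archimedean parameters of $\Pi_0$ are multiplicity-free sums of conjugate-orthogonal characters, so $\Pi_0$ is conjugate-orthogonal and its Asai $L$-function has a pole at $s=1$ \cite[Thms.~2.4.10, 2.5.4]{Mok}. Hence the Eisenstein series attached to $I_+$ have a pole. Their residues form a discrete representation $\Sigma$, which the constant term identifies with the Langlands subrepresentation of $I_-$.

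As before, $\Sigma_\infty$ has the infinitesimal character of $\tV^\vee$ for an algebraic representation $\tV$. We realise $\tV$ as a summand of $H^1(\mathcal A/X)^{\otimes r}$ for some $r$, so that it is pure of weight $r$. The subscript $\fs$ will denote the generalised eigenspace for the unramified Hecke eigenvalues of $\Sigma$.

\begin{proposition}\label{prop_coh}
\begin{enumerate}
\item[(1)] The $L^2$-cohomology $H^i_{(2)}(X,\tV)_\fs$ vanishes unless $i=2q_0+2k$ with $0\leq k\leq dn$. The multiplicity space of $\Sigma_f$ in it, graded by $k$, is a tensor product $\bigotimes_{v\mid\infty}A_v^\ast$. Each $A_v^\ast$ lies in degrees $[0,n]$, with $\dim A_v^0=1$ and $\dim A^1_v=n^2$. The class $\ell_v$ acts on the factor $A^\ast_v$ and satisfies the hard Lefschetz theorem there.
\item[(2)] The classes of $\Sigma$ in degree $2q_0$ have non-zero image in $\Pi_f\otimes H^{q_0}\subset H^{2q_0}(Y_P,\tV)$.
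\item[(3)] The group $\Gamma_{F'}$ acts on $\bigoplus_{i<D}H^i(X_\infty,\tV_L)_\fs$ by a single power of the cyclotomic character.
\item[(4)] The map $H^i_{(2)}(X,\tV)_\fs\to H^i(X,\tV_\C)_\fs$ is bijective for $i<D$. For $2q_0<i<2D-2q_0$, it is injective and its image is the interior cohomology.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The $L^2$-cohomology is computed by the discrete spectrum \cite{BCa}. The $\fs$-part of this spectrum belongs to the Arthur parameter $\Pi_0\boxtimes\operatorname{Sym}^1$, which is simple. By \cite[Thm.~2.5.2]{Mok}, it is therefore the tensor product, over all places, of the sums of the members of the local packets. At a finite place, $\Sigma_v$ occurs once in its packet (\cite[Prop.~8.4.1]{Mok}, \cite{Moe}).

At an infinite place the packet is that of Adams--Johnson \cite{AMR}. It has one member $A_\q(\lambda)$ for each Levi subgroup $\prod_{i=1}^nU(p_i,2-p_i)$ with $\sum p_i=n$. If exactly $m$ of the $p_i$ are zero, the cohomology of this member is that of $(\mathbb P^1)^{n-2m}$, shifted up by $n(n-1)+2m$ \cite{VZ}. The member with $m=0$ contributes $1$ to $\dim A^0_v$ and $n$ to $\dim A_v^1$. The $n(n-1)$ members with $m=1$ each contribute $1$ to $\dim A_v^1$. Finally, $\ell_v$ is a non-zero multiple of the K\"ahler class at $v$, and the hard Lefschetz theorem holds for unitary modules \cite[II.4]{BW}.

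(2) This is an instance of a general phenomenon \cite{RS}; we give a direct proof. By \cite[Thm.~6.16]{VZ}, $\Sigma_v$ is the member with $m=0$. We claim that the relative Lie algebra complex of $I_{-,v}\otimes\tV_v$ vanishes in degrees below $n(n-1)$. The lowest class of $\Sigma_v$ then survives in the cohomology of $I_{-,v}$, which proves (2).

By Frobenius reciprocity, the term of degree $i$ is the weight space of weight $2(a_1,\dots,a_n)$ in $\bigwedge^i\mathfrak p\otimes\tV_v^\vee$, for the compact torus $U(1)^n$ of the minimal Levi subgroup. The highest weight of $\tV_v^\vee$ restricts to $2(a_j-(n+1-2j))_j$. The non-zero weights of $\mathfrak p$ are the roots of $\GL_n$, each occurring twice, and the $n(n-1)$ positive ones sum to $2(n+1-2j)_j$. Pairing with a regular dominant cocharacter shows that all the positive ones are needed. Hence $i\geq n(n-1)$.

(3) By the classification and the theorem of Jacquet--Shalika, the only non-cuspidal support with eigenvalues $\fs$ is that of $I_+$. So only the Siegel stratum contributes to the $\fs$-part of the boundary cohomology, and it does so through $\Pi$ and $\Pi|\det|$. Their coefficient systems occur in the cohomology of the unipotent radical in degrees $q_0$ and $q_0+dn$ respectively. They therefore contribute in degrees $[2q_0,D-1]$ and $[D,D+l_0]$. Thus a single Kostant constituent is relevant in degrees below $D$. By \cite[Thm.~5.3.1]{Pin}, the group $\Gamma_{F'}$ acts on its contribution through a character of the boundary Shimura datum $\mathbb G_m$.

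(4) The cohomology of $I_{+,\infty}$ begins in degree $D$. As in Step 2 of Proposition \ref{prop_image}, the map is therefore bijective for $i<D$ and injective for $i=D$.

Let $\phi$ be a class of $\Sigma$ in degree $2q_0$ with non-zero restriction. By (1), it spans a Galois-stable line, whose character is the one in (3). The non-zero class $\ell_v\phi\in H^{2q_0+2}(X,\tV_L)$ transforms by a different character. It is thus interior, and so has weight $2q_0+2+r$. It follows that the character in (3) has weight $2q_0+r$. Since $H^i(X,\tV)$ has weights at least $i+r$, its $\fs$-part is interior for $2q_0<i<D$. The same holds for $\Pi_0^\vee$, and the assertions for $i\geq D$ follow by Poincar\'e duality.
\end{proof}

\subsection{The adjoint motive and its motivic classes}\label{ssec_motive}
Put $2a=2q_0+r$, and replace $\tV$ by $\tV(a)$, so that the character in Proposition \ref{prop_coh}(3) is trivial. Let $A^0=E\phi$ be the multiplicity space of $\Sigma_f$ in $H^{2q_0}(X,\tV)$. For $0<k<dn$, let $A^k$ be its multiplicity space in the interior part of $H^{2q_0+2k}(X,\tV(k))$.

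Fix $u\in\Sigma_f$ such that $\phi(u)$ restricts to a non-zero element $u_0\otimes\phi_0\in\Pi_f\otimes H^{q_0}$, and fix a principal level under which $u$ is invariant. Evaluation at $u$ embeds $A^k$ in the cohomology of $X$ as a Galois-stable subspace. Let $v_0$ be the place given by $F\subset\C$, write $\ell=\ell_{v_0}$, and define
\[
 W=\ker(\ell^n\colon A^1\to A^{n+1}).
\]
This makes sense because $n+1<dn$. By Proposition \ref{prop_coh}, we have $W_\C=A^1_{v_0}\otimes\bigotimes_{v\neq v_0}A_v^0$. So $W$ has dimension $n^2$, and it contains $\ell\phi$.

Composing the $\O_F$-action on $\mathcal A$ with $c$ defines an involution $\iota$ of $X$, which corresponds to the automorphism $x\mapsto\bar x$ of $\mathbf U$. It fixes each $\ell_v$. It carries $\tV$ to a Tate twist of $\tV^\vee$ and $\Sigma_f$ to $\Sigma_f^\vee$. For $x\in A^k$ and $y\in A^{n-k}$, where $1\leq k\leq n$, put
\[
 \langle x,y\rangle=\int_Xx(u)\cup\Big(\iota^\ast y(u')\cup\prod_{v\neq v_0}\ell_v^n\Big).
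\]
This is the Poincar\'e pairing of two interior classes. By the hard Lefschetz theorem, we can choose $u'\in\Sigma_f$ so that $\langle\ell^n\phi,\phi\rangle=1$. The pairing is then Galois-invariant. For $x,y\in W$, define
\[
 \tr(x)=n\langle\ell^{n-1}x,\phi\rangle,\qquad(x,y)=\tr(x)\tr(y)-n(n-1)\langle\ell^{n-2}x,y\rangle .
\]
Then $W=E\ell\phi\oplus W^0$, where $W^0=\ker(\tr)$, and $(x,\ell\phi)=\tr(x)$.

Let $\mathcal X$ be the $r$-fold fibre power of $\mathcal A$. The group $H^i(X,\tV)$ is a summand of $H^{i+r}(\mathcal X,E(a))$ cut out by algebraic correspondences \cite{Anc}. Thus $W\subset H^{2a+2}(\mathcal X,E(a+1))$ is defined by correspondences and Chern classes, and its bilinear form is defined by intersection numbers. This is the motive of Theorem \ref{thm_introB}.

Let $h(\mathcal X)$ be the cohomological motive of $\mathcal X$ in Voevodsky's category $\operatorname{DM}(F',E)$, and consider the motivic homology group
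\[
 H^{\mathcal M}_{2a+1}(\mathcal X,E(a))=\Hom\big(h(\mathcal X)(a)[2a+1],E\big).
\]
Its elements give classes in the higher Chow group $\operatorname{CH}_a(\overline{\mathcal X},1)_E$ of any smooth compactification. Suppose that such an element $Z$ induces the zero map on $H^{2a+1}$. The fibre of its \'etale realisation then gives an extension of $H^{2a+2}(\mathcal X,L(a+1))$ by $L(1)$. Restricting the extension to $W_L$, we obtain the \emph{regulator}
\[
 \reg(Z)\in H^1(F',W_L^\vee(1)).
\]

Choose a functional $u_0^\ast$ on $\Pi_f$ with $u_0^\ast(u_0)=1$. By Theorem \ref{thm_rat}, we have $H^{q_0+1}=\fv\phi_0$. So each $\gamma\in\fv^\vee$ defines a functional
\[
 \tilde\gamma\colon H^{2q_0+1}(X_\infty,\tV)\to\Pi_f\otimes H^{q_0+1}\to E,\qquad u_1\otimes\theta\phi_0\mapsto u_0^\ast(u_1)\gamma(\theta).
\]
It factors through the $\fs$-part. By Proposition \ref{prop_coh}, it is therefore Galois-invariant and kills the image of $H^{2q_0+1}(X,\tV)$. Consider the exact sequence
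\begin{equation}\label{eq_les}
 H^{2q_0+1}(X)\to H^{2q_0+1}(X_\infty)\xrightarrow{\delta}H^{2q_0+2}(X,X_\infty)\to H^{2q_0+2}(X)\to H^{2q_0+2}(X_\infty)
\end{equation}
with coefficients in $\tV_L(1)$. Push it out along $\tilde\gamma$ and pull it back to $W_L$. We obtain an extension $\mathcal E_\gamma$ of $W_L$ by $L(1)$, whose class we denote by $z_\gamma$.

\begin{proposition}\label{prop_motivic}
There is an $E$-linear map $\gamma\mapsto Z_\gamma$ from $\fv^\vee$ to $H^{\mathcal M}_{2a+1}(\mathcal X,E(a))$ such that $\reg(Z_\gamma)=z_\gamma$ for every $p$.
\end{proposition}
\begin{proof}
Choose a smooth toroidal compactification $j\colon\mathcal X\to\overline{\mathcal X}$ with normal crossings boundary \cite{Lan2}. Let $i$ be the inclusion of the preimage of the zero-dimensional cusps. This preimage is stratified by split tori over $F'$. Let $h_\infty\in\operatorname{DM}(F',E)$ be the direct image of $i^\ast j_\ast E$. Realisation commutes with these operations \cite{CD}. So $h(\mathcal X)\to h_\infty$ realises to a map which contains restriction from $X$ to $X_\infty$, with coefficients in $\tV$, as a direct summand.

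By purity, the restriction of $i^\ast j_\ast E$ to each stratum is a successive extension of Tate objects. Hence $h_\infty$ lies in the triangulated category of mixed Tate motives over $F'$. This category has a $t$-structure of cohomological dimension $1$ \cite[\S1]{DG}, so $h_\infty$ is the sum of its shifted cohomology objects. Fix such a decomposition.

The $p$-adic realisation of mixed Tate motives is fully faithful after extension of scalars to $L$. Indeed, it is bijective on $\Hom(E,E(m))\otimes L$, and it is injective on $\Ext^1(E,E(m))\otimes L$ by Kummer theory and \cite{Sou}; the general case follows by d\'evissage. The functional $\tilde\gamma$ is rational and Galois-invariant, so it is the Betti realisation of a unique morphism $H^{2a+1}(h_\infty)(a)\to E$. Let $Z_\gamma$ be the composite
\[
 h(\mathcal X)(a)[2a+1]\to h_\infty(a)[2a+1]\to E .
\]
The fibre of the first arrow maps to the fibre of $Z_\gamma$. On cohomology, this identifies $\reg(Z_\gamma)$ with the pushout of \eqref{eq_les}.
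\end{proof}

\subsection{Congruence relations}\label{ssec_cong}
Let $\fQ$ be a prime of $\overline F$ above a prime $q\neq p$ which does not divide the level and splits completely in $F'$. The variety $X$ has a smooth toroidal compactification at $q$, with relative normal crossings boundary \cite{Lan}. So the groups in \eqref{eq_les} are unramified at $q$ and can be computed over $\overline\F_q$.

Each $v\mid\infty$, with embedding $\tau$, gives a place $\q_v=\tau^{-1}(\fQ)$ of $F$. The $q$-divisible group $\mathcal A[\q_v^\infty]$ has height $2n$ and Hodge bundle $\omega_\tau$. A subgroup scheme $\mathcal H\subset\mathcal A[\q_v]$ determines a second point of $X$: we divide $\mathcal A[\q_v^\infty]$ by $\mathcal H$ and modify the dual $q$-divisible group accordingly. Over $\F_q$, let $C'_{v,k}$ (resp.\ $C''_{v,k}$) be the closure of the locus where $\mathcal A$ is ordinary and $\mathcal H$ is multiplicative (resp.\ \'etale) of order $q^k$. These correspondences have dimension $D$ and proper projections $p_1,p_2$ to $X$. They act by $p_{1\ast}p_2^\ast$ on integral cohomology, with or without compact supports.

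\begin{proposition}\label{prop_wed}
For each $v$, the polynomials which are symmetric in each of two sets of $n$ variables $b'_v,b''_v$ act on $H^\ast(X,\tV_L)$ and $H^\ast_c(X,\tV_L)$. These actions commute with each other and with the Hecke operators, and they have the following properties.
\begin{enumerate}
\item[(1)] $S_k(b_v')=q^{k(k-1)/2}C'_{v,k}$, and $S_k(b''_v)$ is a non-zero multiple of $C''_{v,k}$.
\item[(2)] $S_k(b'_v,b''_v)$ is $q^{k(k-1)/2}$ times the operator $T_{\q_v,k}$ of $\GL_{2n}(F_{\q_v})$.
\item[(3)] The geometric Frobenius is a scalar multiple of $\prod_vC'_{v,n}$.
\item[(4)] For $v=v_0$, the adjoint of $h(b',b'')$ under $\langle\ ,\ \rangle$ is $h(b'',b')$.
\end{enumerate}
\end{proposition}
\begin{proof}
The similitude group is split at $q$. Wedhorn \cite{Wed} proves that the ordinary locus is then dense in the moduli space of $q$-isogenies modulo $q$. He also proves that the correspondences on the ordinary locus multiply as in the Hecke algebra of the Siegel Levi subgroup, and that reduction of Hecke correspondences is given by the partial Satake transform.

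The composite of the operators defined by two $D$-dimensional cycles on this moduli space is defined by their refined intersection product. That product is again a $D$-dimensional cycle on it, and so is determined on the ordinary locus. Hence Wedhorn's relations hold on cohomology, which gives the action together with (1) and (2).

For (3), our choice of $F'$ ensures that $\fQ\cap F_0$ has a generator $\varpi$ congruent to $1$ modulo the level. The Frobenius isogeny is $\bar\varpi$ times the quasi-isogeny of $\prod_vC'_{v,n}$. The element $\bar\varpi$ acts trivially on $X$ and by a scalar on $\tV$.

For (4), transposition followed by $\iota$ interchanges $C'_{v,k}$ and $C''_{v,k}$, by Cartier duality, and fixes the operators in (2). It therefore interchanges $S_k(b')$ and $S_k(b'')$. The correspondences at $v_0$ commute with $\ell_v$ for $v\neq v_0$, so (4) follows.
\end{proof}

Let $\beta_v$ be the parameter of $\Pi$ at $\q_v$. Its entries have the same complex absolute value, and the parameter of $\Sigma$ is $\beta_v\cup q\beta_v$. By (2), a system of eigenvalues on $A^k_L$ is given, for each $v$, by an $n$-element submultiset $b_v'=I_v$ of $\beta_v\cup q\beta_v$, with complement $b''_v=I_v^c$. Let $m_v\in[0,n]$ be the number of elements of $I_v$ taken from $q\beta_v$.

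The operator $C'_{v,n}$ is pullback by a partial Frobenius. It multiplies $\ell_v$ by $q$ and fixes the other Chern classes. So $\ell_v$ increases $m_v$ by one and leaves $m_{v'}$ unchanged for $v'\neq v$. Since $\ell_v^n\phi\neq0$, the class $\phi$ has $I_v=\beta_v$ for all $v$. From now on we drop the subscript $v_0$, and note that $\q=\fQ\cap F$.

\begin{lemma}\label{lem_eigen}
Every eigenvalue of $\Frob_\fQ$ on $W_L$ is of the form $\beta_i/\beta_j$.
\end{lemma}
\begin{proof}
The partial Frobenius operators preserve $W_L$. For $v\neq v_0$, the operator $\ell_v^n$ is injective on $W$, so $m_v=0$. Since $A^0$ and $A^1$ are pure of weight zero, Proposition \ref{prop_wed}(3) gives $\sum_vm_v=1$. Thus $I$ is obtained from $\beta$ by replacing one entry $\beta_i$ by some $q\beta_j$. Comparing with $\phi$ and taking account of the Tate twist gives the result.
\end{proof}

On $C'_k$ the group scheme $\mathcal H$ is killed by Frobenius, so $\omega_{\mathcal H}$ is locally free of rank $k$. Put $\xi=\det\omega_{\mathcal H}$. The co-Lie complex of $\mathcal H$ is $[p_2^\ast\omega\to p_1^\ast\omega]$. Its cohomology sheaves are $\omega_{\mathcal H}$ and the Frobenius pullback of $\omega_{\mathcal H}$. Hence
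\[
 p_2^\ast\ell-p_1^\ast\ell=(q-1)c_1(\xi).
\]
For an operator $h$, put $\dot h=(h\ell-\ell h)/(q-1)$. Applying this operation $j$ times to $C'_k$ gives
\begin{equation}\label{eq_dot}
 x\mapsto p_{1\ast}\big(c_1(\xi)^j\cup p_2^\ast x\big),
\end{equation}
which preserves integral cohomology. This integrality is what allows us to let $q$ tend to $1$.

\begin{proposition}\label{prop_gram}
Let $\bq$ be a regular Taylor--Wiles sequence with Frobenius $g\in\Gamma_{F'}$. There are vectors $e'_1,\dots,e'_n\in W_L$, fixed by $g$, such that
\[
 \sum_ie'_i=\ell\phi,\qquad\tr(e'_i)=1,\qquad(e'_i,e'_j)=\delta_{ij},\qquad\lim\dot C'_k\phi=\sum_i\partial_iS_k(\alpha)e'_i .
\]
\end{proposition}
\begin{proof}
We work at $\fQ=\fQ_N$. For most $N$, the $2n$ entries of $\beta\cup q\beta$ are distinct, and so the polynomials in $b',b''$ act semisimply on $A^\ast_L$. Let $I_i$ be obtained from $\beta$ by replacing $\beta_i$ by $q\beta_i$. These are the only subsets with product $q\prod_j\beta_j$. Therefore $\ell\phi=\sum_ie'_i$, where $e'_i$ lies in the eigenspace of $I_i$. We have $\ell^ne'_i=0$, since this vector would have $m=n+1$. So $e'_i\in W_L$.

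The polynomial $S_k$ has degree one in each variable. Hence $S_k(I_i)-S_k(\beta)=(q-1)\partial_iS_k(\beta)$, and
\[
 q^{k(k-1)/2}\dot C'_k\phi=\sum_i\partial_iS_k(\beta)e'_i .
\]
The matrices $(\partial_iS_k(\beta))$ converge to an invertible matrix. By \eqref{eq_dot}, the vectors $e'_i$ are therefore bounded as $N$ varies, and they are fixed by $\Frob_\fQ$. Their limits satisfy the first and last identities.

Let $h_i$ be the linear combination of $1$ and the $S_k(b')$ with $h_i(\beta)=0$ and $\partial_jh_i(\beta)=\delta_{ij}$. Its coefficients are bounded. We have $h_i\phi=0$, $h_ie'_j=(q-1)\delta_{ij}e'_j$ and $\dot h_i\phi=e'_i$. Write $\equiv$ for equality up to $q-1$ times a bounded quantity. Taylor expansion and \eqref{eq_dot} give
\[
 \frac{h_i(q\beta)}{q-1}\equiv1,\qquad\frac{h_i(q\beta)-h_i(I_j^c)}{q-1}\equiv\delta_{ij},\qquad\frac{h_i\ell^k-\ell^kh_i}{q-1}\equiv k\ell^{k-1}\dot h_i\equiv k\dot h_i\ell^{k-1}.
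\]
By Proposition \ref{prop_wed}(4), we have $\langle h_ix,\phi\rangle=h_i(q\beta)\langle x,\phi\rangle$. Taking $x=\ell^n\phi$ and dividing by $q-1$, we get $\tr(e'_i)\equiv1$. Taking $x=\ell^{n-1}e'_j$, we get
\[
 \frac{\delta_{ij}}n+(n-1)\langle\dot h_i\ell^{n-2}e'_j,\phi\rangle\equiv\frac1n .
\]
For bounded $x\in A^{n-1}_L$, the same adjunction gives
\[
 \langle\dot h_ix,\phi\rangle=\sum_j\frac{h_i(q\beta)-h_i(I_j^c)}{q-1}\langle x,e'_j\rangle\equiv\langle x,e'_i\rangle .
\]
Hence $n(n-1)\langle\ell^{n-2}e'_j,e'_i\rangle\equiv1-\delta_{ij}$. This says that $(e'_j,e'_i)\equiv\delta_{ij}$.
\end{proof}

\subsection{Reduction of the motivic classes}\label{ssec_red}
Let $g\in\Gamma_{F'(\zeta_{p^\infty})}$, and let $x\in W_L$ be fixed by $g$. Then $z_\gamma(g)(x)=(g-1)\tilde x\in L(1)=L$, for any lift $\tilde x\in\mathcal E_\gamma$ of $x$.
\begin{theorem}\label{thm_reduction}
In the situation of Proposition \ref{prop_gram}, we have $z_\gamma(g)(e'_i)=\pm\gamma(\theta_{\bq,i})$ for all $\gamma\in\fv^\vee$ and all $i$.
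\end{theorem}
\begin{proof}
By \eqref{eq_theta} and Proposition \ref{prop_gram}, it suffices to show that
\begin{equation}\label{eq_goal}
 \lim z_\gamma(\Frob_{\fQ_N})(\dot C'_k\phi)=\pm\gamma(\Theta_{\bq,k}).
\end{equation}
Rescale $\phi$ and $\tilde\gamma$ so that they are integral and Galois-invariant. Fix $m$, and let $\fQ=\fQ_N$ with $N\geq m$. Put $C=C'_k$ and $t=\dot C'_k\phi$.

\textbf{Step 1: a relative class.} The determinant of the $q$th power map on $\operatorname{Lie}\mathcal H$ is a section $\mathsf h$ of $\xi^{q-1}$. It is invertible on the ordinary locus $C^{\mathrm{ord}}$, so $(\xi^{q-1},\mathsf h)$ has a relative Chern class
\[
 \eta\in H^2(C,C^{\mathrm{ord}};\Z_p(1)).
\]
By the Kummer sequence, the reduction of $\eta$ modulo $q-1$ is, up to sign, the coboundary of the $\mu_{q-1}$-torsor of $(q-1)$st roots of $\mathsf h$. On $C^{\mathrm{ord}}$ we have $\omega_{\mathcal H}=\mathcal H^D\otimes_{\F_q}\O_C$, where $\mathcal H^D$ is the Cartier dual. The roots of $\mathsf h$ are then the generators of $\det\mathcal H^D$. The reduction map $\mu_{q-1}\to\mu_{p^m}=\Z/p^m$ is our function $\log$. Hence
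\[
 \eta\equiv\pm\delta(\mathsf s)\pmod{p^m},\qquad\mathsf s=-\log\det\mathcal H^D\in H^1(C^{\mathrm{ord}},\Z/p^m).
\]
In characteristic $q$, the link $X_\infty$ maps to the ordinary locus. So $x=p_{1\ast}(\eta\cup p_2^\ast\phi)$ defines a Frobenius-invariant class in $H^{2q_0+2}(X,X_\infty;\tV_\O(1))$. Its image in $H^{2q_0+2}(X)$ is $(q-1)t$, and
\begin{equation}\label{eq_xb}
 x\equiv\pm\delta(b)\pmod{p^m},\qquad b=p_{1\ast}(\mathsf s\cup p_2^\ast\phi)|_{X_\infty}.
\end{equation}

\textbf{Step 2: the boundary term.} Consider the punctured neighbourhood of a zero-dimensional cusp in the integral model of $X^\ast$ at $\fQ$. Its cohomology restricts isomorphically to that of $X_\infty$ in both characteristics, and this is the specialisation isomorphism. On this neighbourhood, $\mathcal A$ is Mumford's quotient of a torus \cite{Lan}. The $\q$-torsion of the torus is a multiplicative subgroup of $\mathcal A[\q]$. In characteristic $q$ it is the kernel of Frobenius, and over $\C$ it is the subgroup given by the Lagrangian subspace.

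The subgroups of order $q^k$ of this group are classified by a finite \'etale cover, to which $p_2$ and $\mathsf s$ extend. We may therefore compute $b$ over $\C$. Over $Y_P$, the cover is the pullback of $Y_{\q,k}\to Y$, and $\mathsf s$ is the class of Section \ref{ssec_dho}. By Lemma \ref{lem_kostant} and the definition of $\tilde\gamma$, the limit of $\tilde\gamma(b)$ over $N$ and $m$ is $\gamma(\Theta_{\bq,k})$.

\textbf{Step 3: the action of Frobenius.} Let $p^e$ kill the torsion in the terms of the integral version of \eqref{eq_les}. It does not depend on $N$ or $m$. The restriction of $t$ to $X_\infty$ is torsion, so $p^et$ lifts to an integral relative class $\tilde t$. Then
\[
 p^ex=(q-1)\tilde t+\delta(y)
\]
for an integral class $y$. By \eqref{eq_xb}, the class $y\mp p^eb$ modulo $p^m$ is a restriction from $X$. Its multiple by $p^e$ comes from an integral class on $X$, and so is killed by $\tilde\gamma$. Thus $\tilde\gamma(y)\equiv\pm p^e\tilde\gamma(b)\bmod p^{m-e}$.

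Now apply $\Frob_\fQ-1$ to the displayed equation, in $\mathcal E_\gamma$. The class $x$ is invariant, and $\Frob_\fQ$ acts on $L(1)$ by $q$. So
\[
 0=(q-1)\,z_\gamma(\Frob_\fQ)(p^et)+(q-1)\tilde\gamma(y).
\]
It follows that $z_\gamma(\Frob_\fQ)(t)\equiv\pm\tilde\gamma(b)\bmod p^{m-2e}$. Together with Step 2, this proves \eqref{eq_goal}.
\end{proof}
Replacing $Z_\gamma$ and $z_\gamma$ by their negatives if necessary, we assume from now on that the sign is $+$.

\section{Reciprocity and Venkatesh's conjecture}\label{sec_main}
We can now state our main result in full. Its proof occupies the rest of the article.
\begin{theorem}\label{thm_main}
Let $F$ be a CM field which properly contains an imaginary quadratic field $F_0$. Let $\Pi$ be a polarisable cuspidal automorphic representation of $\GL_n(\A_F)$, cohomological of regular weight. Let $\fv$ be as in Theorem \ref{thm_rat}, and let $F'$, $W$ and $Z_\gamma$ be as in Section \ref{sec_mot}. Suppose that $p$ and $E\hookrightarrow L$ satisfy the following:
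\begin{enumerate}
\item[(1)] $p>2n$, the prime $p$ splits in $F_0$, and $\Pi$ is unramified above $p$.
\item[(2)] $\rhobar$ is absolutely irreducible and decomposed generic \cite[Def.~4.3.1]{ACC}.
\item[(3)] The commutator subgroup of $\rhobar(\Gamma_{\widetilde F})$ contains an element with $n$ distinct eigenvalues.
\item[(4)] The Zariski closure of $\rho(\Gamma_F)$ contains $\SL_n$.
\end{enumerate}
Then we have the following:
\begin{enumerate}
\item[(i)] There is a unique isomorphism $\kappa\colon\fv_L^\vee\to H^1_f(F,\ad\rho(1))$ such that
\[\gamma(\theta_{\bq,i})=\loc_{g,i}(\kappa(\gamma))\]
for every residually regular Taylor--Wiles sequence $\bq$ with Frobenius $g$. In particular, the derived Hecke operators generate $\bigwedge\fv_L\cong\bigwedge\Sel^\vee$, and $H_L^\ast$ is free of rank $1$ over this algebra.
\item[(ii)] There is a $\Gamma_{F'}$-equivariant isomorphism $W_L\cong\ad\rho$, carrying $\ell\phi$ to the identity and $(\ ,\ )$ to the trace form, under which
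\[\reg(Z_\gamma)=\kappa(\gamma)|_{\Gamma_{F'}}\qquad\text{for all }\gamma\in\fv^\vee.\]
\end{enumerate}
\end{theorem}
The first two conditions on the isomorphism in (ii) determine it up to a sign on $W^0$. So the comparison of rational structures involves no free scalar.
\begin{corollary}\label{cor_conj}
Let $\mathsf M\subset\Sel$ be the $E$-space of classes whose restriction to $F'$ is a regulator. Then $\mathsf M$ spans $\Sel$. If $\mathsf M\otimes_EL\to\Sel$ is also injective, as is assumed in Venkatesh's conjecture, then $\bigwedge\mathsf M^\vee$ preserves $H^\ast$ and acts freely on it.
\end{corollary}
\begin{proof}
The space $\mathsf M$ contains the $E$-structure $\kappa(\fv^\vee)$ of $\Sel$. Under the assumption the two are equal, and so $\mathsf M^\vee$ acts through $\fv$.
\end{proof}
\begin{remark}
We comment on the assumptions.
\begin{itemize}
\item \emph{Weight and field.} Regularity of the weight is essential to our method, since otherwise the residual representations are not cohomological. The condition $F\neq F_0$ is used both in Section \ref{sec_mot} and below.
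\item \emph{Galois representations.} Assumptions (1) and (2) give access to the results of \cite{AC,ACC,CS}, while (3) and (4) enter the Chebotarev arguments. Suppose that $\Pi$ is the base change of a non-CM Hilbert modular form. Then $\rhobar(\Gamma_{\widetilde F})$ contains $\SL_2(\F_p)$ for large $p$ \cite{Dim}, and (2)--(4) hold; see \cite[Lem.~2.3]{AN} for genericity.
\item \emph{Endoscopy.} We use the classification of \cite{Mok}. The inputs on which it was conditional are supplied by \cite{AGI,HD}. Theorem \ref{thm_rat} does not depend on it.
\end{itemize}
\end{remark}
\begin{remark}
By \eqref{eq_GW}, part (i) implies that $H^1_f(F,\ad\rho)=0$, which is known in greater generality \cite{AC,AHTW}. By \cite[\S3.7]{Mol}, the derived deformation ring of $\rho$ then has homotopy ring $\bigwedge\Sel$. Through $\kappa$, this ring acts on $H^\ast_L=\bigwedge\fv_L\otimes H^{q_0}$ by contraction. This action is free and involves no choices, and the motivic classes $\kappa(\gamma)$ preserve $H^\ast$. We have not compared it with the action constructed by patching in \cite{Mol}.
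\end{remark}

\textbf{From now on}, the assumptions of Theorem \ref{thm_main} are in force.

\subsection{Iwahori level}
Fix a neat level which is maximal at $p$ and at which $\Pi_f$ has invariants. Let $S$ be the set of places above a finite set of rational primes, containing $p$, the primes of the level and the primes ramified in $F$. Let $\fm$ be the maximal ideal of the unramified Hecke algebra given by $\rhobar$.

Let $\bQ$ be a finite set of residually regular Taylor--Wiles sequences which is stable under $c$. Since $\Pi$ is polarisable, any finite set of such sequences is contained in a stable one. We have linear maps
\[
 \theta\colon L^{\bQ\times n}\to\fv_L,\qquad\loc\colon L^{\bQ\times n}\to\Sel^\vee,
\]
which send the basis vectors to the $\theta_{\bq,i}$ and the $\loc_{g,i}$.

Let $Q_N$ be the set of the places $\q_N$ for $\bq\in\bQ$. Their residue characteristics split in $F_0$. Let $\pi\colon Y_N\to Y$ be the cover of Iwahori level at $Q_N$. Any module over $\Delta_N=\prod_{\q\in Q_N}(\F_\q^\times)^n$ defines a local system on $Y_N$. For $N\geq m$, an element $t\in\O^{\bQ\times n}$ defines, through the functions $\log$, a homomorphism $t\colon\Delta_N\to\O_m$. We write $\mathsf s_t\in H^1(Y_N,\O_m)$ for its class.

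For $v\in Q_N$, let $t_{v,1},\dots,t_{v,n}$ be the characters of the Weil group $W_{F_v}$ with values in the pro-$v$ Iwahori Hecke algebra defined in \cite[\S2.2]{ACC}. On inertia they give the diamond operators. Put $a_\sigma=\sum_it_{v,i}(\sigma)$. This operator is central, and it acts on an irreducible representation by the trace of $\sigma$ under the local Langlands correspondence. For $v\notin S\cup Q_N$ and $\sigma\in W_{F_v}$, let $a_\sigma$ be the spherical operator with the same property.

Let $\T_N$ be the algebra generated by the spherical operators outside $S\cup Q_N$ and by all the $t_{v,i}(\sigma)$. It acts on $H^\ast(Y_N,V_\O\otimes\mathcal M)$, functorially in the $\Delta_N$-module $\mathcal M$. Let $\fm_N\subset\T_N$ be the maximal ideal given by $\fm$ and the chosen orderings of the Frobenius eigenvalues. The following lemma is essentially due to Venkatesh \cite{Ven}.
\begin{lemma}\label{lem_iwahori}
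Fix $m$. For most $N$, pullback followed by localisation is an isomorphism
\[
 H^\ast(Y,V_\O/p^m)_\fm\cong H^\ast(Y_N,V_\O/p^m)_{\fm_N}.
\]
The operators corresponding to cup product with $\mathsf s_t$ converge to $\theta(t)$ on the $\Pi$-part.
\end{lemma}
\begin{proof}
We may treat one place $v=\q_N$ at a time. Since $q\equiv1\bmod p^m$, the Iwahori Hecke algebra is the group algebra $\O_m[\Z^n\rtimes\mathfrak S_n]$, with $\Z^n$ generated by the elements $X_i=t_{v,i}(\Frob)$. As $p>n$, the map $\pi^\ast$ is an isomorphism onto the $\mathfrak S_n$-invariants, and $\pi^\ast\pi_\ast$ is the sum over $\mathfrak S_n$. This group permutes simply transitively the maximal ideals given by the $n!$ orderings. The first assertion follows.

Let $\mathsf s_i$ be the logarithm of the $i$th diagonal entry. The classes $\mathsf s_i$ commute with the $X_j$ and are permuted by $\mathfrak S_n$. On $Y_N$, the map $p_2^\ast$ of Section \ref{ssec_dho} becomes $X_1\cdots X_k\pi^\ast$, and the class $\mathsf s$ becomes $\mathsf s_1+\dots+\mathsf s_k$. The degree of $Y_N$ over $Y_{v,k}$ is congruent to $k!(n-k)!$. Therefore
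\[
 \pi^\ast\Theta_{\fQ,k}=\sum_{|J|=k}\Big(\sum_{i\in J}\mathsf s_i\Big)\prod_{j\in J}X_j\;\pi^\ast=\sum_i\mathsf s_i\,\partial_iS_k(X)\,\pi^\ast .
\]
After localisation at $\fm_N$, the operator $X_i$ acts by $\beta_i$ on the image of a $\Pi$-eigenclass. We conclude by comparing with \eqref{eq_theta}.
\end{proof}

\subsection{First-order deformations}\label{ssec_def}
In this subsection, we show that a first-order deformation of a cohomology class gives a first-order deformation of $\rho$ with the expected local behaviour.
\begin{proposition}\label{prop_deform}
If $\loc$ is surjective, then $\ker(\theta)\subset\ker(\loc)$.
\end{proposition}
\begin{proof}
Twist $\Pi$ by an algebraic Hecke character unramified at $p$, so that $w=n-1$ and $\rhobar\oplus\rhobar^{c,\vee}(1-2n)$ is decomposed generic. For the latter, it suffices to put the values of the character at the places above a generic prime $l$ for $\rhobar$ in general position. We adjust the level and $S$ accordingly.

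Let $t\in\ker(\theta)$ be integral, fix $m$, and put $B=\O_m[\epsilon]/(\epsilon^2)$. The statements below hold for most $N$. We call a quantity \emph{bounded} if it is bounded independently of $m$, $N$ and the character $\chi$ introduced in Step 3.

\textbf{Step 1: Hecke eigenvalues in $B$.} Since $\O_F^\times\otimes L\subset\Sel$ and $\loc$ is surjective, the limit of the logarithms
\begin{equation}\label{eq_units}
 \O_F^\times\otimes\Z_p\to\Z_p^{\bQ}
\end{equation}
has finite kernel. As $d\geq2$, some coordinate of this map is non-zero. Let $t'$ be the sum of the $n$ basis vectors belonging to the corresponding sequence. Then $\theta(t')$ is the cup product with a non-zero element of $\Hom(\O_F^\times,L)$, so it is non-zero in $\fv_L$ by Section \ref{ssec_lss}.

Put $i=q_0+(d-1)n$, so that $q_0<i\leq q_0+l_0$. Choose an integral $\Pi$-eigenclass $y$ of degree $i-1$ and an integral $\Pi$-eigenclass $y^\ast$ in homology such that $\varrho=y^\ast(\theta(t')y)$ is non-zero. We use Lemma \ref{lem_iwahori} to regard them as eigenvectors for $\T_N$, with a character $\lambda\colon\T_N\to\O_m$. Since $\theta(t)=0$, we may scale them by a bounded power of $p$ so that $\mathsf s_t\cup y=0$ and $y^\ast(\mathsf s_t\cup-)=0$ modulo $p^m$.

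Let $\Delta_N$ act on $B$ by $1+\epsilon t$. The connecting map of $0\to\O_m\to B\to\O_m\to0$ is the cup product with $\mathsf s_t$. So $y$ lifts to a class $\tilde y\in H^{i-1}(Y_N,V_\O\otimes B)_{\fm_N}$. Put
\[
 x=\mathsf s_{t'}\cup\tilde y\in H^i(Y_N,V_\O\otimes B)_{\fm_N}.
\]
For $T\in\T_N$, we can write $(T-\lambda(T))x=\epsilon x_T$, where $x_T$ is well defined modulo the image of $\mathsf s_t$. Put $\lambda'(T)=y^\ast(x_T)$. Since $y^\ast$ is an eigenvector, $\lambda_B=\lambda+\epsilon\lambda'$ is a ring homomorphism $\T_N\to B$. On the diamond operators we have $\lambda'=\pm\varrho t$. Moreover,
\begin{equation}\label{eq_ann}
 Tx=0\ \Longrightarrow\ \varrho\lambda_B(T)=0 .
\end{equation}
Indeed, reduction modulo $\epsilon$ gives $\varrho\lambda(T)=0$, and then $\epsilon\varrho x_T=0$.

\textbf{Step 2: lifting to torsion-free coefficients.} Let $\tau_1,\tau_2$ be embeddings of $F$ at different archimedean places, and put $\mu=(\tau_1/\tau_2)^k$. Here $k$ is large and divisible, and independent of $m$ and $N$. We claim that there is a Hecke character $\psi$ with values in $\O_m^\times$ which is residually trivial, is unramified outside $p$ and $Q_N$, is tame at $Q_N$, and equals $\mu^{-1}$ on $(\O_F\otimes\Z_p)^\times$.

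Indeed, by \eqref{eq_units}, a fixed power of $\tau_1/\tau_2$ is residually trivial, and its restriction to $\O_F^\times$ extends to a continuous character of $\Z_p^\bQ$. This gives a character of $\widehat\O_F^\times/\O_F^\times$ of the required kind. Composing it with the $h$th power map on id\`ele classes, where $h$ is the class number, gives $\psi$.

Put $V'=V\otimes(\mu\circ\det)$. Multiplication by $\psi\circ\det$ identifies the local system $V_\O\otimes B$ with $V'_\O\otimes B'$, where $B'$ is the twist of $B$ by a character of $\Delta_N$. It twists the Hecke action by $\psi$. Choose an exact sequence
\[
 0\to\Omega\to\mathcal P\to B'\to0
\]
with $\mathcal P$ finite free over $\O[\Delta_N]$. Then $\Omega$ is free over $\O$. Cup product with $\mathsf s_{t'}$ is the connecting map of a self-extension of $B'$, and every such extension is the pushout of this sequence along a map $\Omega\to B'$. Hence $x$ lies in the image of $H^i(Y_N,V'_\O\otimes\Omega)$.

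Regard $\GL_n/F$ as the Siegel Levi subgroup of $\mathbf U$. Since $w=n-1$, the infinitesimal character of $\mathbf U$ determined by $V$ consists, at each place, of two blocks which differ by a shift of $1$. The blocks interlace, and the Kostant representative has length $n(n-1)/2$. Twisting by $\mu$ moves the blocks far apart at two places, in opposite directions, and the lengths there become $0$ and $n^2$. So $V'$ occurs in $H^j(U,\tV')$ for an algebraic representation $\tV'$ of $\mathbf U$, with $j=q_0+n$. Note that $i+j=D$.

\textbf{Step 3: pseudocharacters of dimension $2n$.} This step follows \cite[\S4]{ACC}. Fix a prime $r>n$ different from $p$. Call a character $\chi\colon\Gamma_F\to\mu_r$ \emph{admissible} if it is trivial above $l$ and unramified above the residue characteristics of $S\cup Q_N$. Let $R_\chi$ be the set of places above the rational primes at which $\chi$ ramifies. We twist further by $\chi$. This requires passing to a cover of degree prime to $p$, which loses no information.

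Let $X$ now be the unitary Shimura variety of a corresponding level, maximal at $p$ and Iwahori at $Q_N$. Let $\widetilde\fm$ be the maximal ideal given by $\rhobar\chi\oplus(\rhobar\chi)^{c,\vee}(1-2n)$. This representation is decomposed generic and has length two. By \cite[Thm.~1.1]{CS}, the localised mod $p$ cohomology vanishes below degree $D$, and the compactly supported cohomology vanishes above degree $D$. By \cite[Thm.~2.4.2]{ACC}, only the Siegel stratum contributes to the localised boundary. Hence
\[
 \mathcal N=H^D(X,\tV'_\O\otimes\Omega)_{\widetilde\fm}
\]
is torsion-free and surjects onto $H^D(Y_P,\tV'_\O\otimes\Omega)_{\widetilde\fm}$.

Let $\widetilde\T$ be the algebra generated on $\mathcal N$ by the spherical operators and the unitary analogues $\tilde a_\sigma$ of the operators $a_\sigma$ at $Q_N$. The Satake transform sends $\tilde a_\sigma$ to $a_\sigma+\chi_{\mathrm{cyc}}(\sigma)^{1-2n}a_{\sigma^{-c}}$ \cite[\S\S2.2, 2.4]{ACC}. By Step 2 and Lemma \ref{lem_kostant}(3), if an operator kills $\mathcal N$, then a bounded multiple of its twisted Satake transform kills $x$. After decreasing $m$ by a bounded amount, \eqref{eq_ann} therefore gives a homomorphism $\widetilde\T\to B$.

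The algebra $\widetilde\T$ is reduced. Indeed, it acts semisimply on the interior part of $\mathcal N[1/p]$. It also acts semisimply on the boundary part, which comes from cuspidal representations $\Pi'$ of $\GL_n$ because $\rhobar$ is irreducible. These two parts have no eigensystem in common. The representation $\Pi'|\det|^{-n/2}$ is not unitary, since its induction has regular infinitesimal character. So by the classification, a common eigensystem would have a parameter of Speh type, and this contradicts genericity.

Each eigensystem of $\widetilde\T$ has a Galois representation of dimension $2n$ with the following properties. It is unramified outside $S\cup Q_N\cup R_\chi$, it has trace $\tilde a_\sigma$ at $\sigma$, and it is crystalline above $p$ with bounded Hodge--Tate weights. For the interior part, this is \cite[Thm.~2.3.3]{ACC}. For the boundary part, we use \cite{Var} away from $p$. At $p$ we use the theorem of A'Campo \cite{AC} that the representation attached to $\Pi'$ is crystalline, with the expected weights, if $\Pi'$ is unramified above $p$ and the residual representation is absolutely irreducible and decomposed generic.

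Let $\tilde\rho$ be the product of these representations. Its trace takes values in $\widetilde\T$, and so gives a continuous pseudocharacter $T_\chi\colon\Gamma_{F,S\cup Q_N\cup R_\chi}\to B$ of dimension $2n$. For $v\notin S\cup R_\chi$ and $\sigma\in W_{F_v}$, it satisfies
\begin{equation}\label{eq_T}
 T_\chi(\sigma)=\chi(\sigma)a(\sigma)+\chi^c(\sigma)^{-1}\chi_{\mathrm{cyc}}(\sigma)^{1-2n}a(\sigma^{-c}),\qquad a(\sigma)=\psi(\sigma)\lambda_B(a_\sigma).
\end{equation}

\textbf{Step 4: separating the two halves.} We vary the twist, as in \cite{HLTT,Sch,NT}. Suppose that $\chi\chi^c$ is ramified. On the open set where $\chi\chi^c\neq1$, the function
\[
 f_\chi=\frac{\chi^cT_\chi-T_1}{\chi\chi^c-1}
\]
is continuous, and it agrees with $a$ by \eqref{eq_T}. Take two such characters with disjoint sets $R_{\chi_1}$ and $R_{\chi_2}$. By the Chebotarev density theorem, $f_{\chi_1}=f_{\chi_2}$ wherever both are defined. The group $\Gamma_F$ surjects onto the fibre product of the two Galois groups over $\Gamma_{F,S\cup Q_N}$, and the domain of each $f_{\chi_j}$ meets every fibre. Hence both functions descend to the same function $f$ on $\Gamma_{F,S\cup Q_N}$. It is independent of $\chi$, and
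\[
 T_\chi=\chi f+(\chi^c)^{-1}(T_1-f).
\]

Choose $\chi$ ramified at some place $u$ and unramified at $u^c$. Then $T_\chi$ factors through the image of $\Gamma_F$ in $\Gamma_{F,S\cup Q_N}\times\mu_r\times\mu_r$ under $(\mathrm{id},\chi,\chi^c)$. Inertia at $u$ maps onto the central subgroup $1\times\mu_r\times1$. The idempotent of the identity character of this subgroup cuts out $\chi f$ from $T_\chi$, so $f$ is a pseudocharacter \cite[\S1.2]{BC}. It lifts $\tr\rhobar$, and so has dimension $n$. As $\rhobar$ is absolutely irreducible, we get
\[
 f=\tr(\rho_B\otimes\psi),\qquad\rho_B=(1+\epsilon\mathsf x)\rho,\qquad\mathsf x\in Z^1(\Gamma_{F,S\cup Q_N},\ad\rho_\O/p^m).
\]

\textbf{Step 5: local behaviour.} Let $v\in Q_N$. By the Grunwald--Wang theorem, we may choose $\chi$ with $\chi\chi^c(\Frob_v)\neq1$. Then $\tr\rho_B(\sigma)=\lambda_B(a_\sigma)$ whenever $\sigma\in W_{F_v}$ maps to $\Frob^j$ with $1\leq j\leq n$. The residual Frobenius eigenvalues are distinct and $q\equiv1\bmod p$, so $\rho_B|_{\Gamma_{F_v}}$ is a sum of characters. A Vandermonde argument now shows that the restriction of $\mathsf x$ to inertia is $\sum_i\lambda'(t_{v,i})e_i$.

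Let $v\mid p$, and take $\chi$ as at the end of Step 4. Then $T_\chi$ is the trace of $\rho_1\oplus\rho_1^{c,\vee}(1-2n)$, where $\rho_1=\rho_B\psi\chi$. The two summands are residually absolutely irreducible and distinct, so $B[\Gamma_F]$ surjects onto $M_n(B)\times M_n(B)$. The trace form on this algebra is perfect. Hence the surjection factors through $\mathcal R\otimes_{\widetilde\T}B$, where $\mathcal R$ is the image of $\widetilde\T[\Gamma_F]$ under $\tilde\rho$. Under left multiplication by $\Gamma_{F_v}$, the algebra $\mathcal R$ is a lattice in a crystalline representation with bounded weights. The character $\psi\chi|_{\Gamma_{F_v}}$ lifts to a crystalline character with bounded weights. So $\rho_B|_{\Gamma_{F_v}}$ is a subquotient of such a lattice.

\textbf{Step 6: conclusion.} Let $m\to\infty$, choosing a suitable $N$ for each $m$. Along a subsequence, the restrictions of $\mathsf x$ to the places $v\in S$ converge to cocycles $\mathsf x_v$ with values in $\ad\rho_\O$. Liu \cite{Liu} proves that a lattice is crystalline if all its finite quotients are subquotients of crystalline lattices with weights in a fixed interval. By Step 5, we therefore have $\mathsf x_v\in H^1_f(F_v,\ad\rho)$ for $v\mid p$.

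Let $\mathsf y\in\Sel$ be integral. The sum of the local Tate pairings of $\mathsf x$ with $\mathsf y$ is zero. The terms at $S$ tend to zero: above $p$ by the orthogonality of the Bloch--Kato conditions, and elsewhere by Section \ref{ssec_sel}. At $v\in Q_N$ the class $\mathsf y$ is unramified. A character which restricts to $\log$ on the units pairs with an unramified class in $H^1(F_v,\mu_{p^m})$ to give its value at Frobenius, up to sign. By Steps 1 and 5, the terms at $Q_N$ thus tend to $\pm\varrho\loc(t)(\mathsf y)$. Hence $\loc(t)=0$.
\end{proof}

\subsection{Proof of the main theorem}
Put $\Gamma=\Gamma_{F'(\zeta_{p^\infty})}$, and let $\Gamma_1\subset\Gamma$ be the kernel of $\ad\rho$. The field $F'(\zeta_{p^\infty})$ is abelian over $\widetilde F$. So by assumption (3), the group $\Gamma$ contains a residually regular element $g$. By assumption (4), it acts absolutely irreducibly on $\ad^0\rho$. For $h\in\Gamma_1$, the element $hg$ is residually regular and has the same eigenprojectors $e_i$ as $g$.

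\begin{proof}[Proof of Theorem \ref{thm_main}(i)]
By Lemma \ref{lem_sel}, we can choose $\bQ$ so that $\loc$ is surjective. Then \eqref{eq_GW}, Proposition \ref{prop_deform} and Theorem \ref{thm_rat} give
\[
 l_0\leq\operatorname{rank}(\loc)\leq\operatorname{rank}(\theta)\leq\dim\fv=l_0 .
\]
So $\theta$ is surjective and has the same kernel as $\loc$. This defines an isomorphism $\Sel^\vee\cong\fv_L$, and we let $\kappa$ be its transpose. It is unchanged when $\bQ$ is enlarged, so the required formula holds for every residually regular sequence.
\end{proof}

Extend $z_\gamma$ linearly to $\gamma\in\fv_L^\vee$, and write $\kappa_\gamma$ for $\kappa(\gamma)$. Combining (i) with Theorem \ref{thm_reduction}, we obtain the following. For every residually regular $g\in\Gamma$, there are vectors $e'_i\in W_L$ as in Proposition \ref{prop_gram} such that
\begin{equation}\label{eq_key}
 z_\gamma(g)(e'_i)=\tr\big(\kappa_\gamma(g)e_i\big)\qquad\text{for all }\gamma\in\fv_L^\vee .
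\end{equation}
We first identify the Galois representation $W_L$. The use of congruence relations for such a purpose is familiar; see \cite{Nek}.

\begin{lemma}\label{lem_W}
There is an isomorphism $W^0_L\cong\ad^0\rho$ of representations of $\Gamma_{F'}$.
\end{lemma}
\begin{proof}
Let $W'$ be the semisimplification of $W_L^0$. Let $\mathbf G$ be the Zariski closure of the image of $\Gamma_{F'}$ in $\PGL_n\times\GL(W')$; it surjects onto $\PGL_n$. By Lemma \ref{lem_eigen} and the Chebotarev density theorem, the eigenvalues of any element of $\mathbf G$ on $W'$ are among its eigenvalues on $\ad\rho$. So the kernel of $\mathbf G\to\PGL_n$ is a normal unipotent subgroup, and is therefore trivial. Thus $W'$ is a representation of $\PGL_n$ whose weights are roots or zero. Its irreducible constituents are trivial or adjoint. As $\dim W'=n^2-1$, either the lemma holds or $\Gamma_{F'}$ acts unipotently on $W_L$.

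Suppose the latter. Since $l_0>d-1$, we can choose $\gamma$ such that $\kappa_\gamma$ is a non-zero class with values in $\ad^0\rho(1)$. Let $\Gamma_2\subset\Gamma$ be the kernel of the action on $\mathcal E_\gamma$. This action is unipotent, so $\Gamma/\Gamma_2$ is a pro-$p$ group. Replacing $g$ by its prime-to-$p$ part does not change $\rhobar(g)$, so we may assume that $g\in\Gamma_2$.

For $h\in\Gamma_1\cap\Gamma_2$, apply \eqref{eq_key} to $g$ and to $hg$. This gives $\tr(\kappa_\gamma(h)e_i)=0$ for all $i$. On the other hand, $\kappa_\gamma(\Gamma_1)$ spans $\ad^0\rho$ by Lemma \ref{lem_sel}, and $\kappa_\gamma([g,h])=(g-1)\kappa_\gamma(h)$ for $h\in\Gamma_1$. Hence $\kappa_\gamma(\Gamma_1\cap\Gamma_2)$ spans a non-zero $\Gamma$-stable subspace, which must be all of $\ad^0\rho$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(ii)]
The form $(\ ,\ )$ is Galois-invariant, and it is non-zero on $W^0_L$ because $(e'_1-e'_2,e'_1-e'_2)=2$. After at most a quadratic extension of $L$, we can rescale the isomorphism of Lemma \ref{lem_W} so that it is an isometry. We extend it to $W_L$ by sending $\ell\phi$ to the identity. From now on we identify $W_L$ and its dual with $\ad\rho$.

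Let $g\in\Gamma$ be residually regular. The space of $g$-invariants in $\ad\rho$ has the two orthonormal bases $(e_i)$ and $(e'_i)$, and each of them sums to the identity. For $x\in\ad\rho$, put
\[
 \mathsf N(x)=\sum_i\tr(xe_i)^2=\sum_i\tr(xe'_i)^2 .
\]
Then \eqref{eq_key} gives
\[
 \tr z_\gamma(g)=\tr\kappa_\gamma(g),\qquad\mathsf N(z_\gamma(g))=\mathsf N(\kappa_\gamma(g)).
\]
These identities no longer involve the vectors $e'_i$. They hold, with the same form $\mathsf N$, for all the elements $h^kg$ with $h\in\Gamma_1$ and $k\in\Z$. We have $z_\gamma(h^kg)=kz_\gamma(h)+z_\gamma(g)$, and likewise for $\kappa_\gamma$. Let a superscript $0$ denote the trace-free part. Comparing leading coefficients in $k$, we find that
\[
 \tr z_\gamma(h)=\tr\kappa_\gamma(h),\qquad\mathsf N(z^0_\gamma(h))=\mathsf N(\kappa^0_\gamma(h))\qquad\text{for all }h\in\Gamma_1 .
\]

So the quadratic form $\mathsf N(x)-\mathsf N(y)$ vanishes on the additive group of pairs $(z_\gamma^0(h),\kappa_\gamma^0(h))$. By polarisation, it vanishes on their $L$-span. This span is a $\Gamma$-stable subspace of $\ad^0\rho\oplus\ad^0\rho$, so it equals $\ad^0\rho\otimes J$ for a subspace $J\subset L^2$. The subspace $J$ must be isotropic for $x^2-y^2$. Therefore, on $\Gamma_1$, either $z_\gamma^0=\kappa_\gamma^0$ or $z^0_\gamma=-\kappa^0_\gamma$.

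Each alternative defines a linear subspace of $\fv_L^\vee$, so one of them holds for all $\gamma$. Changing the sign of the isometry on $W_L^0$ if necessary, we may assume that it is the first. Then $z_\gamma$ and $\kappa_\gamma$ agree on $\Gamma_1$, and by Lemma \ref{lem_sel} they agree in $H^1(F',\ad\rho(1))$. Since $z_\gamma=\reg(Z_\gamma)$ by Proposition \ref{prop_motivic}, the theorem is proved.
\end{proof}

\begin{thebibliography}{AHTW26}
\bibitem[A'C24]{AC} L.~A'Campo, \emph{Rigidity of automorphic Galois representations over CM fields}, Int. Math. Res. Not. (2024); arXiv:2202.14022.
\bibitem[AHTW26]{AHTW} L.~A'Campo, B.~Hevesi, J.~A.~Thorne and D.~Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem[ACC+23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
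\bibitem[AN20]{AN} P.~Allen and J.~Newton, \emph{Monodromy for some rank two Galois representations over CM fields}, Doc. Math. 25 (2020).
\bibitem[Anc15]{Anc} G.~Ancona, \emph{D\'ecomposition de motifs ab\'eliens}, Manuscripta Math. 146 (2015).
\bibitem[AMR18]{AMR} N.~Arancibia, C.~M{\oe}glin and D.~Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse 27 (2018).
\bibitem[AGI+24]{AGI} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, preprint (2024).
\bibitem[BC09]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BC83]{BCa} A.~Borel and W.~Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem[BW00]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
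\bibitem[Car12]{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CS24]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem[Cas04]{Cas} A.~Caspar, \emph{Realisations of Kummer--Chern--Eisenstein motives}, arXiv:math/0405324.
\bibitem[CD16]{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).
\bibitem[Clo90]{Clo} L.~Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[DHRV22]{DHRV} H.~Darmon, M.~Harris, V.~Rotger and A.~Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).
\bibitem[DS20]{DS} C.~Davidescu and A.~J.~Scholl, \emph{Extensions in the cohomology of Hilbert modular varieties}, arXiv:2003.07827.
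\bibitem[DG05]{DG} P.~Deligne and A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem[Dim05]{Dim} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem[Fra98]{Fra} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem[FS98]{FS} J.~Franke and J.~Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
\bibitem[GV18]{GV} S.~Galatius and A.~Venkatesh, \emph{Derived Galois deformation rings}, Adv. Math. 327 (2018).
\bibitem[HD26]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HT17]{HT} D.~Hansen and J.~A.~Thorne, \emph{On the $\GL_n$-eigenvariety and a conjecture of Venkatesh}, Selecta Math. 23 (2017).
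\bibitem[HLTT16]{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
\bibitem[HV19]{HV} M.~Harris and A.~Venkatesh, \emph{Derived Hecke algebra for weight one forms}, Exp. Math. 28 (2019).
\bibitem[HP23]{HP} A.~Horawa and K.~Prasanna, \emph{Motivic action for Siegel modular forms}, arXiv:2307.04115.
\bibitem[Lan12]{Lan2} K.-W.~Lan, \emph{Toroidal compactifications of PEL-type Kuga families}, Algebra Number Theory 6 (2012).
\bibitem[Lan13]{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.
\bibitem[Liu07]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[M{\oe}11]{Moe} C.~M{\oe}glin, \emph{Multiplicit\'e $1$ dans les paquets d'Arthur aux places $p$-adiques}, in On certain $L$-functions, Clay Math. Proc. 13, 2011.
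\bibitem[Mok15]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Mol26]{Mol} D.~Molin, \emph{On derived Galois deformation rings in characteristic $0$ and a conjecture of Venkatesh}, arXiv:2611.28988.
\bibitem[Nek18]{Nek} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[NT16]{NT} J.~Newton and J.~A.~Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
\bibitem[Pin92]{Pin} R.~Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math. Ann. 292 (1992).
\bibitem[PV21]{PV} K.~Prasanna and A.~Venkatesh, \emph{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).
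\bibitem[RS11]{RS} J.~Rohlfs and B.~Speh, \emph{Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes}, in On certain $L$-functions, Clay Math. Proc. 13, 2011.
\bibitem[Sch15]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sil20]{Sil} J.~Silliman, \emph{Irrational periods of Hilbert Eisenstein series via toroidal compactification}, arXiv:2002.11033.
\bibitem[Sou81]{Sou} C.~Soul\'e, \emph{On higher $p$-adic regulators}, in Algebraic $K$-theory (Evanston 1980), Lecture Notes in Math. 854, 1981.
\bibitem[Var24]{Var} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\neq p$}, Forum Math. Sigma 12 (2024).
\bibitem[Ven19]{Ven} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
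\bibitem[VZ84]{VZ} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984).
\bibitem[Wed00]{Wed} T.~Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).
\end{thebibliography}

\end{document}
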